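# The Cheeger–Goresky–MacPherson conjecture with coefficients in a variation of Hodge structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a complex space with arbitrary singularities, equipped with a hermitian metric, such as the Fubini–Study metric of a projective variety. We prove that the $L^2$ de Rham complex with coefficients in a polarized complex variation of Hodge structure is the intersection complex. We also prove the $L^2$ Stokes theorem in every degree. For compact $X$ the Hodge Laplacian has discrete spectrum, and in the Kähler case its kernel carries the Hodge and Lefschetz decompositions.

## 1. Introduction

Let $X$ be a reduced, second countable complex space of pure dimension $n$. Let $Z\subset X$ be a nowhere dense closed analytic subset containing the singular locus, and put $X^\circ=X\setminus Z$. A *hermitian metric on $X$* is a hermitian metric on $X^\circ$ which, near each point of $X$, is quasi-isometric to the metric induced by a local embedding in $\mathbb C^m$. Its local quasi-isometry class is intrinsic to $X$. We fix such a metric.

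Let $V$ be a polarized complex variation of Hodge structure on $X^\circ$, with its Hodge metric and flat connection $d$. Let $\mathcal L^k=\mathcal L^k(V)$ be the sheaf on $X$ of measurable $V$-valued $k$-forms $u$ such that $u$ and $du$ are square integrable locally on $X$. Here $du$ is taken in the sense of distributions on $X^\circ$. These sheaves are modules over the Lipschitz functions, so they are fine. The *graph norm* is $\|u\|+\|du\|$. We normalize $IC_X(V)$ to equal the local system $V$, in degree $0$, on $X^\circ$.

### Previous results

Cheeger, Goresky and MacPherson [CGM] conjectured that $H^*_{(2)}(X_{\rm reg})\cong IH^*(X)$ for a projective variety with the Fubini–Study metric, and that the harmonic forms satisfy the Kähler package.

* **Isolated singularities, constant coefficients.** After work of Cheeger [Ch] on conical metrics and of Hsiang–Pati [HP] on surfaces, Ohsawa [O1] proved the isomorphism, using work of Saper [Sa]. Pardon and Stern [PS] proved the Kähler package. Grieser and Lesch [GL] proved the $L^2$ Stokes theorem outside degrees $n-1,n$, and discreteness of the spectrum outside degrees $n,n\pm1$.
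* **Complete metrics.** Zucker [Zu], Cattani–Kaplan–Schmid [CKS] and Kashiwara–Kawai [KK] treated Poincaré-type metrics on complements of normal crossing divisors. For arbitrary $X$, the main theorem of Shentu and Zhao [SZ, Theorem 1.4] identifies the $L^2$ complex with $IC_X(V)$ for a specially constructed complete metric. That metric depends on a resolution of singularities. They record the Fubini–Study case as open [SZ, Conjecture 1.3].
* **Announcements.** The general case with constant coefficients was announced in [O2], but the later literature [PS, SZ] treats it as open. The preprint [Lu] also announces the constant-coefficient isomorphism. I have not verified these arguments and do not use them.

### New results

**Theorem A.** *For all $X$, $Z$ and $V$ as above, and every hermitian metric on $X$:*

1. *Every compactly supported section of $\mathcal L^k$ is a graph-norm limit of smooth forms with compact support in $X^\circ$.*
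2. *There is a canonical isomorphism $\mathcal L^\bullet\cong IC_X(V)$ in the derived category.*

*In particular, if $X$ is compact, then $d_{\min}=d_{\max}$ in every degree and*
$$H^k_{(2)}(X^\circ,V)\cong IH^k(X,V)\qquad\text{for all }k.$$

**Theorem B.** *Let $X$ be compact, and let $\Delta=dd^*+d^*d$, where $d=d_{\min}=d_{\max}$.*

1. *The operator $\Delta$ has compact resolvent in every degree.*
2. *If $(X,\omega)$ is a Kähler space, then $(1+\Delta)^{-1}$ commutes with the projections onto Hodge types, with $L=\omega\wedge$, and with $\Lambda=L^*$. Consequently $H^*_{(2)}(X^\circ,V)$ has a Hodge decomposition by harmonic forms and satisfies the hard Lefschetz theorem and the Hodge–Riemann relations.*

Theorem A replaces the auxiliary metric of [SZ] by the intrinsic, incomplete one. The case $V=\mathbb C$ is the Cheeger–Goresky–MacPherson conjecture. No quasi-unipotence of the monodromy is assumed.

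The theorem of [SZ] also allows certain harmonic bundles without a Hodge grading. Our proof uses the grading and does not cover those. We also do not compare the Hodge structure in Theorem B with Saito's.

### Method

Lipschitz stratifications and induction on dimension reduce Theorem A to a single point. There, radial integration solves $d\beta=\alpha$ with the loss of a large power of the distance. The main step, Theorem 2.3, removes this loss in all degrees $\le n$, including the middle degree.

The estimates are of Donnelly–Fefferman type [DF]. Approximation by complete metrics and deformation of weights come from Ohsawa [O1, O3] and [SZ], and the logarithmic Hardy weight appears in [PS]. The additional ingredient is Lemma 2.1(b), which lets us use weights that are not plurisubharmonic. It rests on the finiteness of the Hodge grading, much as Simpson's basic estimate rests on nilpotence of the Higgs field.

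## 2. Removing a polynomial weight

In this section $(M,\omega)$ is a Kähler manifold of dimension $n$, and $V=\bigoplus V^s$ is a polarized complex variation of Hodge structure on $M$. All forms are $V$-valued, and stars denote formal adjoints.

### 2.1. Consequences of the Kähler identities

Write $d=\partial+\bar\partial+\theta+\bar\theta$, where $\partial+\bar\partial$ is unitary, $\theta$ is the Higgs field, and $\bar\theta$ is its adjoint. Give a $V^s$-valued form of type $(i,j)$ the *index* $i+s$. Forms of different index are orthogonal. The operator $d'=\partial+\bar\theta$ raises the index by one, and $d''=\bar\partial+\theta$ preserves it. We use Deligne's Kähler identities [Zu, §2], [S2]:
$$[\Lambda,d']=i\,d''^*,\qquad d'd'^*+d'^*d'=d''d''^*+d''^*d''.$$
Suppose all indices lie in a set of $\ell$ consecutive integers, and put $C_0=10\ell^3$.

For a smooth real function $f$, set
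$$d_f=e^fde^{-f},\qquad Q_f(u)=\|d_fu\|^2+\|d_f^*u\|^2 .$$
For a one-form $\xi$ we have $|\xi\wedge u|^2+|(\xi\wedge)^*u|^2=|\xi|^2|u|^2$. Hence, for real functions $f,g$ and $0\le\chi\le1$,
$$
\begin{aligned}
Q_f(u)^{1/2}&\le Q_g(u)^{1/2}+\big\||d(f-g)|\,u\big\|,\\
Q_f(\chi u)^{1/2}&\le Q_f(u)^{1/2}+\big\||d\chi|\,u\big\|.
\end{aligned}\tag{2.1}
$$
Put
$$B=\partial f\wedge,\qquad \bar B=\bar\partial f\wedge,\qquad P=d'-\bar B,\qquad R=d''-B,$$
so that $d_f=P+R$. Finally put $A_f=[\Lambda,\,i\partial\bar\partial f\wedge]$ and
$$E(u)=\|Pu\|^2+\|P^*u\|^2+\|Ru\|^2+\|R^*u\|^2.$$

**Lemma 2.1.** *For smooth compactly supported $u$:*

(a) $Q_f(u)=E(u)+2(A_fu,u)$.

(b) $\big\||\partial f|\,u\big\|^2\le C_0\big(E(u)+\tfrac12\|B^*u\|^2+\tfrac12\|\bar B^*u\|^2\big)$.

*Proof.* (a) Since $[\Lambda,\bar B]=iB^*$, we have $[\Lambda,P]=iR^*$. Also $P^2=-\partial\bar\partial f\wedge$. Therefore
$$PR^*+R^*P=-i[\Lambda,P^2]=A_f .$$
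Expanding $Q_f$ gives (a).

(b) Decompose $u=\sum u_p$ by index. Then
$$(Pu)_{p+1}=d'u_p-\bar Bu_{p+1},\qquad (Ru)_p=d''u_p-Bu_{p-1},\qquad (R^*u)_p=d''^*u_p-B^*u_{p+1}.$$
The Kähler identities give $\|d'u_p\|\le\|d''u_p\|+\|d''^*u_p\|$. Thus
$$\|\bar Bu_{p+1}\|\le\|Bu_{p-1}\|+\|B^*u\|+\|Pu\|+\|Ru\|+\|R^*u\|.$$
Let $x_p=\||\partial f|u_p\|$. Since $x_{p+1}\le\|\bar Bu_{p+1}\|+\|\bar B^*u\|$, we get $x_{p+1}\le x_{p-1}+J$, where
$$J=\|B^*u\|+\|\bar B^*u\|+\|Pu\|+\|Ru\|+\|R^*u\|.$$
Starting below the smallest index, we obtain $x_p\le\ell J$ for all $p$. So $\sum x_p^2\le\ell^3J^2$, and Cauchy–Schwarz gives (b). ∎

### 2.2. A Hardy inequality

Assume now that
$$\omega=i\partial\bar\partial e^\phi,\qquad \phi\text{ smooth and plurisubharmonic},\qquad r=e^{\phi/2}.$$
Then $i\partial\bar\partial\phi=r^{-2}\omega-i\partial\phi\wedge\bar\partial\phi\ge0$. Hence
$$\sigma:=r^2|\partial\phi|^2\in[0,1],\qquad |d\phi|^2\le2r^{-2},\qquad |dr|\le1.\tag{2.2}$$
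Fix $N\ge4C_0$ and put $\kappa=1/(C_0N)$.

**Lemma 2.2.** *Let $f=F(\phi)$, where $a=F'$ satisfies $0<a\le N$ and $a'\le a$. For every smooth compactly supported form $u$ of degree $k\le n-1$,*
$$Q_f(u)\ge\int_M\mu(\phi)\,r^{-2}|u|^2,\qquad \mu=\min\{a,\ 2a'+\kappa a^2\}.$$

*Proof.* At a given point choose a unitary coframe $\xi_1,\dots,\xi_n$ with $\partial\phi=\sqrt\sigma\,r^{-1}\xi_1$. Then
$$r^2\,i\partial\bar\partial f=a\,\omega+\sigma(a'-a)\,i\xi_1\wedge\bar\xi_1 .$$
Consider a monomial of degree $k$ containing exactly $j\in\{0,1,2\}$ of the factors $\xi_1,\bar\xi_1$. The operator $r^2A_f$ multiplies it by
$$(n-k)a+(1-j)\sigma(a'-a).$$
Write $u=u^\top+u^\perp$, where $u^\top$ is the part with $j=0$. At points where $d\phi=0$, take $u^\top=u$. Since $a'\le a$,
$$r^2\langle A_fu,u\rangle\ge a|u^\perp|^2+\big((1-\sigma)a+\sigma a'\big)|u^\top|^2.$$

The operators $B^*$ and $\bar B^*$ annihilate $u^\top$, and $|\partial f|^2=\sigma a^2r^{-2}\le Nar^{-2}$. So Lemma 2.1(b) gives
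$$\kappa\int\sigma a^2r^{-2}|u|^2\le E(u)+\int ar^{-2}|u^\perp|^2 .$$
Inserting both inequalities in Lemma 2.1(a), we find
$$Q_f(u)\ge\int r^{-2}\Big(a|u^\perp|^2+\big[2(1-\sigma)a+\sigma(2a'+\kappa a^2)\big]|u^\top|^2\Big).$$
Both coefficients are at least $\mu$. ∎

### 2.3. The main estimate

**Theorem 2.3.** *In the setting of §2.2, assume that $M$ carries a complete Kähler metric of the form $i\partial\bar\partial\psi$. Let $\alpha$ be a form of degree $k$, $1\le k\le n$, with $(1+r^2)^N\alpha\in L^2$. Suppose there are smooth compactly supported forms $w_j$ with*
$$\|r^{2N}(\alpha-dw_j)\|\to0 .$$
*Then $\alpha=d\beta$ for a form $\beta$ satisfying*
$$\Big\|\frac{(1+r^2)^N}{r(1+|\phi|)}\,\beta\Big\|\le C\,\|(1+r^2)^N\alpha\|,\tag{2.3}$$
*where $C$ depends only on $N$ and $\ell$.*

*Proof.* **Step 1: the weights.** Choose a smooth function $b:\mathbb R\to[1/N,\infty)$ such that
$$-b\le b'\le0,\qquad b(t)=-4t\ \ (t\le-2),\qquad b(t)=1/N\ \ (t\gg0).$$
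For $T\ge5$, choose a smooth $b_T\ge1/N$, equal to $b$ on $[-T,\infty)$, such that
$$-b_T\le b_T'\le\kappa/4,\qquad b_T(t)=1/N\ \ (t\ll0).$$
To construct it, move left from $-T$, level the function off, and then let it descend slowly to $1/N$.

The function $a_T=1/b_T$ satisfies the hypotheses of Lemma 2.2, and
$$\mu_T=\min\{a_T,(\kappa-2b_T')a_T^2\}.$$
Thus $\mu_T\ge\kappa a_T^2/2$ everywhere, and $\mu_T\ge8a_T^2$ on $[-T,-2]$.

Let $0\le\zeta_T\le1$ be smooth, supported in $[-T,-2]$, and equal to $1$ on $[1-T,-3]$. Define
$$F_T(t)=\int_{-3}^ta_T,\qquad W_T(t)=\int_{-3}^t(1-\zeta_T)a_T .$$
We regard all these functions as functions on $M$ by composing with $\phi$. By (2.2),
$$|d(F_T-W_T)|^2\le2\zeta_T^2a_T^2r^{-2}\le\tfrac14\mu_Tr^{-2}.$$
Lemma 2.2 and (2.1) therefore give
$$\|\mu_T^{1/2}u/r\|\le2\,Q_{W_T}(u)^{1/2}\tag{2.4}$$
for smooth compactly supported $u$ of degree $k-1$. Lemma 2.2 with $a\equiv N$ also gives
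$$2\|u/r\|\le Q_{N\phi}(u)^{1/2}.\tag{2.5}$$

The weights have the following properties, with $c,C>0$ independent of $T$.

* (i) $W_T'(t)=N$ for large $|t|$. In particular $e^{W_T}\le C_Tr^{2N}$ for some constant $C_T$.
* (ii) $e^{W_T}\le C(1+r^2)^N$ everywhere.
* (iii) $e^{W_T}\mu_T^{1/2}\ge c(1+r^2)^N/(1+|\phi|)$ on $\{\phi\ge1-T\}$.

**Step 2.** We claim that for every smooth compactly supported $w$ of degree $k-1$, there is $\beta$ with
$$d\beta=dw,\qquad \|e^{W_T}\mu_T^{1/2}\beta/r\|\le2\|e^{W_T}dw\|.\tag{2.6}$$

First suppose that the hermitian metric $r^{-2}\omega$ is complete. Then there are compactly supported cutoffs $\chi_j\to1$ with $|d\chi_j|\le1/(jr)$. By (2.1) and Fatou's lemma, (2.4) and (2.5) hold for every smooth $u$ of degree $k-1$ with $u/r\in L^2$.

Subtract from $w$ its orthogonal projection onto the closed forms, for the norm $\|e^{W_T}\cdot\|$. Call the result $\beta$, and put $u=e^{W_T}\beta\in L^2$. Then
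$$d_{W_T}u=e^{W_T}dw,\qquad d_{W_T}^*u=0,$$
so $u$ is smooth by ellipticity. By (i) and (2.2), $d(W_T-N\phi)$ is bounded. Hence $Q_{N\phi}(u)<\infty$.

For $\tau>0$, let $\chi=r/(r+\tau)$. Then $\chi u/r\in L^2$ and $|d\chi|\le\chi/r$. By (2.5) and (2.1),
$$2\|\chi u/r\|\le Q_{N\phi}(u)^{1/2}+\|\chi u/r\|.$$
Letting $\tau\to0$ shows that $u/r\in L^2$. Now (2.4) applies to $u$ and gives (2.6).

In general, put $\phi_\epsilon=\phi+\epsilon\psi$ and $\omega_\epsilon=i\partial\bar\partial e^{\phi_\epsilon}$. The metric $e^{-\phi_\epsilon}\omega_\epsilon\ge\epsilon\,i\partial\bar\partial\psi$ is complete. So there is a solution $\beta_\epsilon$ of (2.6) for the data $(\phi_\epsilon,\omega_\epsilon)$. These data converge locally uniformly to $(\phi,\omega)$ as $\epsilon\to0$, and $dw$ has compact support. Hence a subsequence of $\beta_\epsilon$ converges weakly in $L^2_{\rm loc}(M)$. Its limit satisfies (2.6), by lower semicontinuity on each compact set.

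**Step 3.** Fix $T$ and apply (2.6) to $w_j$. By (i), $e^{W_T}dw_j\to e^{W_T}\alpha$ in $L^2$. Taking a weak local limit gives $\beta_T$ with
$$d\beta_T=\alpha,\qquad\|e^{W_T}\mu_T^{1/2}\beta_T/r\|\le2\|e^{W_T}\alpha\|.$$
Now let $T\to\infty$. By (ii) and (iii), a subsequence of $\beta_T$ converges weakly in $L^2_{\rm loc}(M)$ to a solution satisfying (2.3). ∎

## 3. Lipschitz geometry near a point

We return to $X$ and fix $x\in Z$. We shrink $X$ around $x$ when necessary.

### 3.1. Coordinates controlling the Hodge metric

We use Simpson's basic estimate [S1, §2], in the form stated in [SS]. For a polarized complex variation of Hodge structure on the punctured unit disc,
$$|\theta(t\partial_t)|\le C/\big|\log|t|\big|,$$
where $C$ depends only on the rank.

**Lemma 3.1.** *There are an embedding $(X,x)\subset(\mathbb C^m,0)$ and an integer $s\le m$ such that $X^\circ\cap\{z_1\cdots z_s\ne0\}$ is dense in $X$, and on this set every tangent vector $\xi$ satisfies*
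$$|\theta(\xi)|\le C\Big(|\xi|+\sum_{j\le s}|\xi_j/z_j|\Big).$$

*Proof.* Take a projective resolution $\pi:\widetilde X\to X$, isomorphic over $X^\circ$, such that $\pi^{-1}Z$ is a simple normal crossing divisor. At each $p\in\pi^{-1}(x)$ there are local coordinates $t_1,\dots,t_n$ with $\pi^{-1}Z\subset\{t_1\cdots t_n=0\}$, which extend meromorphically to a neighbourhood of $\pi^{-1}(x)$.

Indeed, take ratios of sections of a high power $H$ of a relatively ample line bundle. For each component $D$ of $\pi^{-1}Z$ through $p$, use as numerator a section of $H(-D)$ that generates it at $p$. Obtain the remaining coordinates from sections with prescribed one-jets. On components of $\widetilde X$ not containing $p$, set $t_i=1$. Since $\pi$ is a proper modification, each $t_i$ is a quotient of two non-zero-divisors of $\mathcal O_{X,x}$.

The basic estimate on coordinate discs gives $|\theta(\xi)|\le C\sum|dt_i(\xi)/t_i|$ near $p$. Cover $\pi^{-1}(x)$ by finitely many such neighbourhoods. We obtain non-zero-divisors $f_j\in\mathcal O_{X,x}$ with
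$$|\theta(\xi)|\le C\sum_j|df_j(\xi)/f_j|.$$
The units among the $f_j$ contribute $O(|\xi|)$. Adjoin the others as coordinates to any local embedding. ∎

Fix this embedding. Fix also a complex Whitney stratification near $0$, with closed skeleta
$$X=X_n\supset X_{n-1}=Z\supset\dots\supset X_0=\{0\}.$$
Let $\mathcal A$ be the finite family consisting of the $X_j$, the coordinate hyperplanes, and their iterated singular loci.

Call a vector field on an open subset of $\mathbb C^m$ *admissible* if it is Lipschitz and tangent to the regular part of every $A\in\mathcal A$. We view vector fields as $\mathbb C^m$-valued functions. Admissibility is preserved by multiplication by bounded complex-valued Lipschitz functions.

The flow of an admissible field $v$ preserves every $A\in\mathcal A$. To see this, assume by induction on dimension that it preserves $A_{\rm sing}$. A trajectory through $A_{\rm reg}$ then never meets $A_{\rm sing}$, and it stays in $A_{\rm reg}$ by uniqueness for Lipschitz differential equations.

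Tangency to the hyperplanes gives $|v_j|\le C|z_j|$ locally. By Lemma 3.1 and continuity, $\theta(v)$ is bounded locally on $X$. A flat section $e$ along a trajectory satisfies $\big|\frac d{dt}|e|^2\big|\le4|\theta(v)||e|^2$. Gronwall's inequality now gives:

**(F)** *As long as trajectories stay in a fixed compact subset of the domain of $v$, the time-$t$ flow distorts distances by at most $e^{C|t|}$. Parallel transport along it distorts the Hodge metric by at most $e^{C|t|}$.*

### 3.2. A Lipschitz radial field

We use the existence of Lipschitz stratifications, due to Mostowski [Mo] and, in the following form, to Parusiński [P1], [P2, §1].

*A compact subanalytic set $S$ has a filtration by closed subanalytic sets $S^j$, with $\mathring S^j=S^j\setminus S^{j-1}$ empty or a smooth $j$-manifold, such that each member of a given finite family of compact subanalytic subsets is a union of strata, and such that the following hold. Let $\Pi_q$ be the orthogonal projection onto the tangent space of the stratum through $q$.*

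* **(L1)** *For $q,q'\in\mathring S^j$, we have $|\Pi_q-\Pi_{q'}|\le C|q-q'|/\operatorname{dist}(q,S^{j-1})$.*
* **(L2)** *Every Lipschitz vector field on $S^{j-1}$ tangent to the strata extends to such a field on $S^j$.*

Condition (L1) is usually stated for $|q-q'|$ small compared with $\operatorname{dist}(q,S^{j-1})$. For the other pairs it is automatic after enlarging $C$.

**Lemma 3.2.** *Near $0$ there is an admissible field $v$ with $\operatorname{Re}\langle v(z),z\rangle=|z|^2$.*

*Proof.* Stratify a small closed ball compatibly with $\mathcal A$. In particular $\{0\}$ is a stratum. We have
$$|\Pi_qq-q|=o(|q|)\qquad(q\to0).\tag{3.1}$$
Otherwise curve selection would give an analytic arc in a stratum, ending at $0$, whose tangent and secant lines have different limits.

We prove by induction on $j$ that, for every $\eta>0$, there is a Lipschitz field $v$ on $S^j$, tangent to the strata, with $|v(q)-q|\le\eta|q|$ near $0$. For $j=0$ take $v=0$.

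For the inductive step, take such a field on $S^{j-1}$ for $\eta/4$, and extend it to $v'$ on $S^j$ by (L2). Let $K\ge1$ be a Lipschitz constant of $v'-\mathrm{id}$. Put $\delta(q)=\operatorname{dist}(q,S^{j-1})\le|q|$ and $\epsilon=\eta/(4K)$. Comparing with a nearest point of $S^{j-1}$ gives, near $0$,
$$|v'(q)-q|\le\tfrac\eta2|q|+K\delta(q)\le\eta|q|\qquad\text{if }\delta(q)\le2\epsilon|q|.\tag{3.2}$$
Let $\chi_0:\mathbb R\to[0,1]$ be Lipschitz, equal to $0$ on $(-\infty,\epsilon]$ and to $1$ on $[2\epsilon,\infty)$. Set
$$\chi(q)=\chi_0(\delta(q)/|q|),\qquad g(q)=\Pi_qq-v'(q),\qquad v=v'+\chi g,$$
with $\chi(0)=0$. By (3.1) and (3.2), $|v(q)-q|\le\eta|q|$ near $0$.

By (L1), $g$ is Lipschitz on $\{\delta(q)\ge\epsilon|q|\}$. Moreover $|g(q)|\le C|q|$ and $|\chi(q)-\chi(q')|\le C|q-q'|/|q|$. These three facts show that $\chi g$ is Lipschitz, which completes the induction.

Take $j=2m$ and $\eta=1/2$. The resulting field is admissible. Multiply it by $|z|^2/\operatorname{Re}\langle v(z),z\rangle$. This factor is bounded and has gradient $O(1/|z|)$, while $v=O(|z|)$. So the product is still Lipschitz. ∎

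### 3.3. Products and radial integration

Rescale so that everything above is defined near the closed unit ball. Put
$$U=X\cap\{|z|<1\},\qquad Y=U\setminus\{0\},\qquad M=U\cap X^\circ .$$
Any smaller ball centred at $0$ can be used in the same way.

We use the standard fact that pullback by a locally bi-Lipschitz homeomorphism of manifolds commutes with $d$ on forms $u$ with $u,du\in L^2_{\rm loc}$.

**Lemma 3.3.** *Every $y\in Y$ has a neighbourhood that is bi-Lipschitz homeomorphic to $X'\times I^2$. Here $I$ is an open interval, and $X'$ is a local hyperplane section of pure dimension $n-1$, transverse to the strata. The homeomorphism respects the strata and the orientation. It identifies the local system $V$ with the pullback of $V|_{X'\cap X^\circ}$, with uniformly equivalent metrics.*

*Proof.* Since $v(y)\neq0$, there is a complex linear form $\lambda$ with $\lambda(v(y))\ne0$. Near $y$, the fields $v/\lambda(v)$ and $iv/\lambda(v)$ are admissible. Let $\Phi^1,\Phi^2$ be their flows. The hyperplane $H=\{\lambda=\lambda(y)\}$ is transverse to all strata near $y$. The map
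$$\Phi(z,t_1,t_2)=\Phi^1_{t_1}\Phi^2_{t_2}(z),\qquad z\in H,$$
satisfies $\lambda\circ\Phi=\lambda(y)+t_1+it_2$. It is Lipschitz, and flowing backwards gives a Lipschitz inverse. Take $X'=X\cap H$ near $y$. The product structure shows that $X^\circ\cap H$ is dense in $X'$, so $X'$ has pure dimension $n-1$. The assertion about $V$ follows from (F). ∎

**Lemma 3.4.** *There is $N_0\geq 0$ with the following property. Let $\alpha\in\Gamma(Y,\mathcal L^k)$ be closed and vanish near $|z|=1$. Then $\alpha=d\beta_0$, where $\beta_0\in\Gamma(Y,\mathcal L^{k-1})$ vanishes near $|z|=1$. If $\alpha\in L^2(M)$, then $|z|^{N_0}\beta_0\in L^2(M)$. For $k=0$ the conclusion is $\alpha=0$.*

*Proof.* The flow $\Phi_t$ of $v$ satisfies $|\Phi_t(z)|=e^t|z|$. So $\Sigma=X^\circ\cap\{|z|=1\}$ is smooth, and the flow gives a locally bi-Lipschitz homeomorphism $(-\infty,0)\times\Sigma\to M$. By (F), the pulled-back Riemannian and Hodge metrics agree with the product ones up to factors $Ce^{C|t|}$.

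Write $\alpha=\alpha_0+dt\wedge\alpha_1$ and put
$$\beta_0(t)=-\int_t^0\alpha_1(\tau)\,d\tau.$$
Closedness gives $\partial_t\alpha_0=d_\Sigma\alpha_1$. Since $\alpha$ vanishes near $t=0$, it follows that $d\beta_0=\alpha$. Finally,
$$\|\beta_0(t)\|^2_{L^2(\Sigma)}\le|t|\int_t^0\|\alpha_1(\tau)\|^2_{L^2(\Sigma)}\,d\tau\le Ce^{C|t|}\|\alpha\|^2_{L^2(M\cap\{|z|\ge e^t\})}.$$
This proves both integrability assertions. ∎

## 4. Proof of Theorem A

Call a compactly supported section of $\mathcal L^k$ *approximable* if it satisfies assertion (1). Using a cutoff, the approximants can be supported in any given neighbourhood of its support. If $u$ is approximable, then so is $du$. Moreover
$$\int du\wedge w=(-1)^{k+1}\int u\wedge dw\tag{4.1}$$
for every section $w$ of $\mathcal L^{2n-k-1}(V^*)$ defined near the support of $u$.

Assertion (1) is local, by partitions of unity. Assertion (2) is local as well. Indeed, $IC_X(V)$ is independent of the stratification and is characterized by local axioms, uniquely up to a unique isomorphism extending the identity of $V$ [GM], [Bo, Ch. V].

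Both assertions are classical at points of $X^\circ$, and this covers $n=0$. We argue by induction on $n$, for all spaces and all variations simultaneously. Fix $x\in Z$ and use the notation of §3. Each step below applies to both $V$ and $V^*$.

### Step 1. The theorem holds on $Y$

By Lemma 3.3 we may work on $X'\times I^2$ with product metrics.

Embed $I^2$ in the torus $(\mathbb R/2\pi\mathbb Z)^2$. The Fourier series of a compactly supported section $u$ converges in graph norm. Each Fourier mode has the form
$$u_\nu=e^{i\nu\cdot t}\sum_Jdt_J\wedge u_{\nu,J},\qquad u_{\nu,J}\in\Gamma_c(X',\mathcal L^\bullet_{X'}).$$
The $u_{\nu,J}$ are approximable by induction. After a cutoff in $t$, we obtain approximants to $u$ with compact support in $X^\circ$. Mollifying them proves (1).

For (2), the pullback map $\mathrm{pr}^{-1}\mathcal L^\bullet_{X'}\to\mathcal L^\bullet_{X'\times I^2}$ is a quasi-isomorphism. This is the usual $L^2$ Poincaré lemma ([Ch], [SZ, Lemma 4.1]), applied to each interval. Its homotopy is $u\mapsto\int_\tau^t\iota_{\partial_t}u$, averaged over $\tau$. By induction $\mathcal L^\bullet_{X'}\cong IC_{X'}(V)$. Deligne's construction of the intersection complex commutes with stratified homeomorphisms and with products by $I^2$. This proves (2) on $Y$.

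### Step 2. Primitives in degrees at most $n$

Put $\rho=|z|\,(1+|\log|z||)$. This function is bounded on $U$ and tends to $0$ at the origin.

**Proposition 4.1.** *For every compact $K\subset U$ there are a compact $K'\subset U$ and a constant $C$ with the following property. If $k\le n$ and $\alpha\in\Gamma(U,\mathcal L^k)$ is closed and supported in $K$, then $\alpha=d\beta$, where $\beta$ is approximable, is supported in $K'$, and satisfies*
$$\|\beta/\rho\|\le C\|\alpha\|.$$

*Proof.* For $k=0$, Lemma 3.4 gives $\alpha=0$. Assume $k\ge1$.

Choose a slightly smaller ball containing $K$, and rescale it to be the unit ball. It then suffices to find $\beta$ in the graph closure of $C_c^\infty(M)$ satisfying the estimate. Its extension by zero will have the required properties in the original ball.

Let $\omega_0=i\partial\bar\partial|z|^2$. On $M$ put
$$\phi=\log\frac{|z|^2}{1-|z|^2},\qquad r=e^{\phi/2},\qquad\omega=i\partial\bar\partial e^\phi .$$
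The function $\phi$ is plurisubharmonic, and $\omega_0\le\omega\le3(1+r^2)^3\omega_0$. So for forms of degree $j$,
$$\|u\|_{\omega_0}\le C\|(1+r^2)^{3j/2}u\|_\omega .\tag{4.2}$$
On each smaller ball, $\omega$ is comparable to $\omega_0$ and $r$ is comparable to $|z|$. Fix $N\ge\max\{4C_0,\,2n,\,N_0+1\}$. We check the two hypotheses of Theorem 2.3.

*A complete metric.* Choose holomorphic functions $g_i$ defining $Z$ near $\overline U$, scaled so that $G=\sum|g_i|^2<e^{-1}$. Put
$$\psi_1=-\log(1-|z|^2),\qquad\psi_2=-\log(-\log G).$$
Then $i\partial\bar\partial\psi_j\ge i\partial\psi_j\wedge\bar\partial\psi_j$ for $j=1,2$, and $\psi_1$ is strictly plurisubharmonic. The exhaustion function $\psi_1-\psi_2$ of $M$ therefore has bounded gradient for the Kähler metric $i\partial\bar\partial(\psi_1+\psi_2)$. So that metric is complete.

*Approximation with a polynomial weight.* Take $\beta_0$ from Lemma 3.4. Let $\eta_\tau$ be a cutoff that vanishes for $|z|\le\tau$, equals $1$ for $|z|\ge2\tau$, and satisfies $|d\eta_\tau|\le C/|z|$. By dominated convergence,
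$$\big\||z|^{N_0+1}\big(d(\eta_\tau\beta_0)-\alpha\big)\big\|_{\omega_0}\to0\qquad(\tau\to0).$$
The forms $\eta_\tau\beta_0$ have compact support in $Y$, inside a fixed smaller ball. By Step 1 they are approximable. Hence there are $w_j\in C_c^\infty(M)$ with $\|r^{2N}(\alpha-dw_j)\|_\omega\to0$.

Theorem 2.3 now gives $\beta$ with $d\beta=\alpha$ and
$$\Big\|\frac{(1+r^2)^N}{r(1+|\phi|)}\,\beta\Big\|_\omega\le C\|\alpha\|_{\omega_0}.\tag{4.3}$$
Near $0$, the function $r(1+|\phi|)$ is comparable to $\rho$. Everywhere it is at most $C(1+r^2)$. Thus (4.2) and (4.3) give $\|\beta/\rho\|_{\omega_0}\le C\|\alpha\|_{\omega_0}$.

Finally, let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and put $\chi_j=\chi(\phi/j)$. Then $\chi_j$ has compact support in $Y$. Its differential is supported in $\{|\phi|\ge j\}$, and by (2.2),
$$|d\chi_j|_\omega\le\frac{C}{r(1+|\phi|)}.$$
By (4.2), (4.3) and dominated convergence, $\|d\chi_j\wedge\beta\|_{\omega_0}\to0$. So $\chi_j\beta\to\beta$ in graph norm. Each $\chi_j\beta$ is approximable by Step 1, which finishes the proof. ∎

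### Step 3. The Stokes theorem

Let $u\in\Gamma_c(U,\mathcal L^k)$ with $k<n$. Apply Proposition 4.1 to $du$, obtaining $\beta$, and then to the closed form $u-\beta$. We get
$$u=\beta+d\beta',\qquad\|\beta/\rho\|\le C\|du\|,\qquad\|\beta'/\rho\|\le C(\|u\|+\|du\|).\tag{4.4}$$
The forms $\beta$ and $\beta'$ are approximable. For $u$ supported in a fixed compact set, the constant $C$ is fixed and $\beta,\beta'$ are supported in a fixed compact subset of $U$. In particular $u$ is approximable.

Now let $k\ge n$. The minimal closed extension of $d$ is the adjoint of the maximal extension of its formal adjoint. Using the Hodge star, $u$ is therefore approximable provided (4.1) holds for every $V^*$-valued form $w$ of degree $2n-k-1$ with $w,dw\in L^2(M)$.

Multiply $w$ by a cutoff equal to $1$ near the support of $u$. Its degree is less than $n$, so it is approximable by the case just proved. Thus (4.1) holds, and assertion (1) follows.

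### Step 4. Vanishing in degrees at least $n$

Let $\gamma\in\Gamma(U,\mathcal L^k)$ be closed.

*The case $k>n$.* Let $U'\Subset U$ be a smaller ball. Let $w\in C_c^\infty(U'\cap X^\circ)$ be $V^*$-valued of degree $2n-k$, and write $w=\beta+d\beta'$ as in (4.4). By (4.1),
$$\Big|\int\gamma\wedge w\Big|=\Big|\int\gamma\wedge\beta\Big|\le C_\gamma\|dw\|.\tag{4.5}$$
So $dw\mapsto\int\gamma\wedge w$ is a well-defined bounded functional. Representing it by an $L^2$ form gives $\eta\in L^2(U'\cap X^\circ)$ with $d\eta=\gamma$.

*The case $k=n$.* By Step 1, the complex of Fréchet spaces $\Gamma(Y,\mathcal L^\bullet)$ computes $IH^*(Y,V)$. These groups are finite dimensional, since $IC_X(V)$ is constructible and $Y$ is a relatively compact subanalytic open set. By the open mapping theorem, $d\Gamma(Y,\mathcal L^{n-1})$ is closed in the space of forms that are $L^2$ locally on $Y$.

Suppose $\gamma|_Y$ is not exact. By Hahn–Banach there is a $V^*$-valued $L^2$ form $\alpha$ of degree $n$, with compact support in $Y$, that annihilates all exact forms and satisfies $\int\alpha\wedge\gamma\ne0$. The first property implies $d\alpha=0$. Proposition 4.1 gives $\alpha=d\beta$ with $\beta$ approximable. Then (4.1) gives $\int\alpha\wedge\gamma=0$, a contradiction.

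Hence $\gamma=d\eta$ on $Y$. Let $\chi$ be a cutoff with compact support in $U$, equal to $1$ near $0$. The form $\gamma-d((1-\chi)\eta)$ is closed and compactly supported in $U$, so it is exact by Proposition 4.1. Thus
$$H^n\big(\Gamma(U,\mathcal L^\bullet)\big)=0.\tag{4.6}$$

The ball $U$ can be arbitrarily small. Therefore $\mathcal H^k(\mathcal L^\bullet)_0=0$ for all $k\ge n$.

### Step 5. Degrees less than $n$

Let $j:Y\hookrightarrow U$ be the inclusion. By fineness, $Rj_*j^*\mathcal L^\bullet=j_*j^*\mathcal L^\bullet$. We show that
$$\mathcal H^k(\mathcal L^\bullet)_0\longrightarrow\mathcal H^k(j_*j^*\mathcal L^\bullet)_0$$
is bijective for $k<n$. Below, $\chi$ is a cutoff with sufficiently small support, equal to $1$ near $0$.

*Injectivity.* Let $\gamma$ be a closed section of $\mathcal L^k$ near $0$, with $\gamma=d\eta$ on a punctured neighbourhood. The form $\chi\gamma+d\chi\wedge\eta$ is a closed element of $\Gamma_c(U,\mathcal L^k)$. It is exact by Proposition 4.1, and it equals $\gamma$ near $0$.

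*Surjectivity.* Let $\gamma$ be a closed section of $\mathcal L^k$ on a punctured neighbourhood. Since $k+1\le n$, Proposition 4.1 gives $\beta\in\Gamma_c(U,\mathcal L^k)$ with $d\beta=d\chi\wedge\gamma$. In particular $\beta$ is closed near $0$. The form $\chi\gamma-\beta$ is closed on $Y$ and vanishes near $|z|=1$. By Lemma 3.4 it is exact on $Y$. So the class of $\beta$ maps to the class of $\gamma$.

The cohomology sheaves of $IC_Y(V)$ vanish in degrees $\ge n$. Steps 1, 4 and 5 therefore give
$$\mathcal L^\bullet|_U\cong\tau_{<n}Rj_*IC_Y(V)=IC_U(V).$$
This completes the induction. For compact $X$, taking global sections gives the last assertion of Theorem A. ∎

## 5. Proof of Theorem B

### 5.1. Compact resolvent

We first prove the following statement for every $X$, by induction on $n$.

**(C)** *Let $u_j$ and $w_j$ be sections of $\mathcal L^k(V)$ and $\mathcal L^{2n-k}(V^*)$, supported in a fixed compact set and bounded in graph norm. If one of the two sequences tends weakly to $0$, then $\int u_j\wedge w_j\to0$.*

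The statement is symmetric and local, and it is trivial for $n=0$. Using a cutoff, it applies equally when only one sequence has fixed compact support and the other is bounded in graph norm near that support. By passing to subsequences and subtracting weak limits, we may assume that both sequences tend weakly to $0$.

Fix a point $x$. Enlarging $Z$ by this point if necessary, use the notation of §3.

*On $Y$.* Work on $X'\times I^2$ and expand in Fourier modes as in §4, Step 1. For each fixed $\nu$, the integral $\int u_{j,\nu}\wedge w_{j,-\nu}$ tends to $0$ by induction. For $\nu\ne0$, let $H_\nu$ be contraction with $\nu\cdot\partial_t/(i|\nu|^2)$. On the $\nu$-th mode, $dH_\nu+H_\nu d$ is the identity. By (4.1),
$$\Big|\int u_{j,\nu}\wedge w_{j,-\nu}\Big|\le\frac1{|\nu|}\Big(\|u_{j,\nu}\|\,\|dw_{j,-\nu}\|+\|du_{j,\nu}\|\,\|w_{j,-\nu}\|\Big).$$
By Cauchy–Schwarz, the sum over large $|\nu|$ is small uniformly in $j$. This proves (C) on $Y$.

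*On $U$, for $k<n$.* By (4.4) and (4.1),
$$\int u_j\wedge w_j=\int\beta_j\wedge w_j\pm\int\beta_j'\wedge dw_j .$$
The forms $\beta_j,\beta'_j$ are bounded in graph norm. Since $\rho\to0$ at the origin, their $L^2$ norms on a small ball around $0$ are uniformly small. After cutting off that ball, the remaining integrals tend to $0$ by (C) on $Y$. The case $k>n$ follows by symmetry.

*On $U$, for $k=n$.* Choose a ball $U'\Subset U$ containing the fixed compact support. Apply (4.5) to $\gamma=du_j$. It gives $\eta_j$ on $U'$ with
$$d\eta_j=du_j,\qquad \|\eta_j\|\le C\sup_\beta\Big|\int du_j\wedge\beta\Big|.$$
Here $\beta$ ranges over $(n-1)$-forms of graph norm at most $1$, supported in a fixed compact subset of $U$. By the preceding case, $\|\eta_j\|\to0$.

The forms $u_j-\eta_j$ are closed and bounded in $L^2(U')$. By (4.6) for $U'$ and the open mapping theorem, $u_j-\eta_j=d\xi_j$, with $\xi_j$ bounded in $L^2$ on a fixed neighbourhood of the supports of the $w_j$. Then
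$$\int u_j\wedge w_j=\int\eta_j\wedge w_j\pm\int\xi_j\wedge dw_j\to0,$$
again by the preceding case. This proves (C).

Now let $X$ be compact. Suppose $u_j$ tends weakly to $0$ and is bounded in $\operatorname{Dom}d\cap\operatorname{Dom}d^*$. Apply (C) with $w_j$ the conjugate-linear Hodge star of $u_j$. We get $\|u_j\|\to0$. So this domain embeds compactly in $L^2$, which proves Theorem B(1).

### 5.2. The Kähler package

By resolution of singularities, $X^\circ$ is the complement of a normal crossing divisor in a compact Kähler manifold. It therefore has a complete Kähler metric $\omega'$ of Poincaré type [Zu, §3]. Put $\omega_\epsilon=\omega+\epsilon\omega'$.

Let $D_\epsilon=d+d_\epsilon^*$ for this metric. By completeness, $D_\epsilon$ and $D_\epsilon^2$ are essentially self-adjoint on $C_c^\infty(X^\circ)$ [Che]. By the Kähler identities, $G_\epsilon=(1+D_\epsilon^2)^{-1}$ therefore commutes with the Hodge type projections and with $L_\epsilon=\omega_\epsilon\wedge$.

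Let $D=d+d^*$ for $\omega$. It is self-adjoint, and $D^2=\Delta$. By Theorem A(1), its domain consists of all $u\in L^2$ whose distributional derivatives $du$ and $d^*u$ are in $L^2$.

Fix $w\in C_c^\infty(X^\circ)$ and put $u_\epsilon=(D_\epsilon\pm i)^{-1}w$. Then
$$\|u_\epsilon\|_\epsilon^2+\|du_\epsilon\|_\epsilon^2+\|d_\epsilon^*u_\epsilon\|_\epsilon^2=\|w\|_\epsilon^2 .$$
Any weak limit $u$ in $L^2_{\rm loc}(X^\circ)$, as $\epsilon\to0$, has $u,du,d^*u\in L^2(\omega)$ and satisfies $(d+d^*\pm i)u=w$. By the description of the domain, $u=(D\pm i)^{-1}w$. Since
$$2i(1+D^2)^{-1}=(D-i)^{-1}-(D+i)^{-1},$$
it follows that $G_\epsilon w$ converges weakly in $L^2_{\rm loc}(X^\circ)$ to $Gw$, where $G=(1+\Delta)^{-1}$.

The type projections do not depend on $\epsilon$, so they commute with $G$. Also $\|(L_\epsilon-L)w\|_\epsilon\to0$ and $\|G_\epsilon\|\le1$. Passing to the limit in $G_\epsilon L_\epsilon w=L_\epsilon G_\epsilon w$ gives $GL=LG$. Taking adjoints gives $G\Lambda=\Lambda G$.

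The finite-dimensional space $\ker\Delta=\ker(G-1)$ represents $H^*_{(2)}(X^\circ,V)$. It is stable under the type projections, $L$ and $\Lambda$. This gives the Hodge decomposition and, through the resulting $\mathfrak{sl}_2$-action, the hard Lefschetz theorem. Primitive classes have pointwise primitive harmonic representatives. Integrating the pointwise Hodge–Riemann relations finishes the proof. ∎
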